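\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hB}{\widehat{\mathcal{B}}}
\newcommand{\nic}{\mathfrak{B}}
\newcommand{\YD}[1]{{}^{#1}_{#1}\mathcal{YD}}
\newcommand{\op}{\mathrm{op}}
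\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Autbr}{\operatorname{Aut}^{\mathrm{br}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\cf}{cf}
\newenvironment{enum}{\begin{enumerate}[label=\textup{(\alph*)}]}{\end{enumerate}}

\begin{document}

\title[On the structure of Drinfel'd doubles and their actions]{On the structure of Drinfel'd doubles and their actions on finite dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Montgomery and Schneider showed that the action of a Taft algebra on $\kk[u]/(u^n-\beta)$ extends to the Drinfel'd double, and Cline examined how far this depends on special features of the Taft algebras. We show that a grading alone produces an algebra of this kind, and that this algebra controls the double. Up to rescaling the degrees, every $\Z$-graded non-degenerate braided finite tensor category has a unique triangular decomposition: it is the category of Yetter-Drinfel'd modules over a connected graded braided Hopf algebra. Hence a finite tensor category is Morita equivalent to a non-trivial graded bosonization if and only if its Brauer-Picard group contains $\Gm$. We deduce an isomorphism theorem for doubles of bosonized Nichols algebras, which decides when two pointed Hopf algebras with abelian groups of grouplikes have twist equivalent doubles. We also prove that the indecomposable exact module categories over any finite tensor category are parametrized by a projective variety.
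\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

The base field $\kk$ is algebraically closed of characteristic $0$. Hopf algebras are finite-dimensional, and tensor categories and tensor functors are as in \cite{EGNO}.

The Drinfel'd double $D(H)$ turns any Hopf algebra $H$ into a source of solutions of the quantum Yang-Baxter equation, and a $D(H)$-module algebra carries a solution compatible with its multiplication. A basic example comes from the Taft algebra $T_n(q)$, which is generated by a grouplike $g$ and a $(g,1)$-skew primitive $x$ with $g^n=1$, $x^n=0$ and $xg=qgx$, for $q$ a primitive $n$th root of unity.

\begin{theorem}[\cite{MS}]\label{thm:ms}
Let $n>2$ and $0\neq\beta\in\kk$. The action of $T_n(q)$ on $\kk[u]/(u^n-\beta)$ with $g\cdot u=qu$ and $x\cdot u=1$ extends in exactly one way to an action of $D(T_n(q))$.
\end{theorem}

Cline asked whether other Hopf algebras have such module algebras, how they are parametrized, and when the action extends to the double \cite[Question~1.3]{Cl}. He gave the answers for several relatives of $T_n(q)$, including $u_q(\mathfrak{sl}_2)$. In each of those cases the double is assembled from a Cartan part and two nilpotent parts, and this decomposition is supplied by the definition of $H$. Here we assume no such description.

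\begin{question}\label{questions}
Let $H$ be an arbitrary Hopf algebra.
\begin{enum}
\item What makes $D(H)$ act on an algebra like that of Theorem~\ref{thm:ms}, and when does $D(H)$ have a triangular decomposition?
\item How unique is the decomposition? In particular, when do two pointed Hopf algebras have equivalent doubles?
\item How are all the finite-dimensional $H$-simple module algebras parametrized?
\end{enum}
\end{question}

These are questions about the non-degenerate braided category $\Rep D(H)$, and we treat all such categories at once. Section~\ref{sect:basics} collects background, including the definition of a grading on a tensor category. Sections~\ref{sect:graded}, \ref{sect:nichols} and \ref{sect:moduli} take up parts (a), (b) and (c) in turn.

For (a), a grading is all that is needed. Every $\Z$-grading singles out a braided commutative algebra $A$, which for $D(T_n(q))$ is the member $\beta=0$ of the family above. Studying the modules over $A$ gives our main result. A graded Hopf algebra $R$ is called \emph{connected} if $R=\one\oplus\bigoplus_{n>0}R_n$.

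\begin{theorem}\label{thm:main}
Let $\cB$ be a non-degenerate braided finite tensor category with a $\Z$-grading. After multiplying all degrees by a positive integer, there are a non-degenerate braided finite tensor category $\cS$, a connected graded Hopf algebra $R$ in $\cS$, and a graded braided equivalence
\[
\cB\simeq\YD{R}(\cS).
\]
The grading determines the pair $(\cS,R)$ up to equivalence.
\end{theorem}

Nothing is assumed about the simple objects of $\cB$, and the grading may have degrees of both signs.

\begin{corollary}\label{cor:main}
\begin{enum}
\item Let $Q\neq Q_0$ be a $\Z$-graded factorizable Hopf algebra whose R-matrix has degree $0$, for instance the double of any Hopf algebra with a non-trivial $\Z$-grading. Then $Q$ is twist equivalent to a double bosonization $R^*\otimes J\otimes R$ in the sense of \cite{Ma}, where $J$ is a factorizable Hopf algebra and $R\neq\kk$ is a connected graded Hopf algebra in $\Rep J$.
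\item The Brauer-Picard group of a finite tensor category $\cC$ contains $\Gm$ if and only if $\cC$ is Morita equivalent to the category ${}^R\cC_0$ of $R$-comodules in a finite tensor category $\cC_0$, for some connected graded Hopf algebra $R\neq\one$ in the center $\cZ(\cC_0)$.
\end{enum}
\end{corollary}

Since triangular decompositions correspond to one-parameter groups of symmetries, the conjugacy of maximal tori applies to them. This answers (b).

\begin{theorem}\label{thm:iso}
Let $K,K'$ be semisimple Hopf algebras, and let $V\in\YD{K}$ and $V'\in\YD{K'}$ have finite-dimensional Nichols algebras. The following are equivalent.
\begin{enum}
\item The quasitriangular Hopf algebras $D(\nic(V)\#K)$ and $D(\nic(V')\#K')$ are twist equivalent.
\item Some braided equivalence $\YD{K}\to\YD{K'}$ takes an iterated Weyl groupoid reflection of $V$ to $V'$.
\end{enum}
\end{theorem}

In particular, we classify pointed Hopf algebras with abelian groups of grouplikes up to categorical Morita equivalence (Corollary~\ref{cor:pointed}).

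For (c), recall that simple algebras in a finite tensor category $\cC$, up to Morita equivalence, are the same as indecomposable exact $\cC$-module categories \cite{EO,CSZ}. When $\cC$ is semisimple there are finitely many, by Ocneanu rigidity \cite{ENO}. This fails already for $T_n(q)$ \cite{EO}. What survives in general is compactness.

\begin{theorem}\label{thm:moduli}
Let $\cC$ be a finite tensor category, for instance $\Rep H$. The Morita classes of simple algebras in $\cC$ are the points of a projective variety $\cY$, possibly reducible. It is the coarse moduli space of Lagrangian algebras in $\cZ(\cC)$, and every algebraic family of simple algebras in $\cC$ over a variety induces a morphism from that variety to $\cY$.
\end{theorem}

We now describe the closest earlier work. Majid \cite{Ma} and Laugwitz and Walton \cite{LW} construct $\cB$ from $(\cS,R)$. Creutzig, Lentner and Rupert \cite{CLR} and Lentner and Mombelli \cite{LM} recognize $\cB$ as $\YD{R}(\cS)$ once a commutative algebra and a splitting functor are available. We use their result as our last step; the new point is that a grading forces both to exist. The implication (b)$\Rightarrow$(a) of Theorem~\ref{thm:iso} is due to Heckenberger, Schneider, Barvels, Lentner and Schweigert \cite{He,HS,BLS}, and we prove the converse. We rely throughout on the theory of exact algebras in \cite{CSZ,SY1,SY2}.

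Two ideas are borrowed from elsewhere. The degeneration in Section~\ref{subsect:degenerate} is modelled on Vinberg's asymptotic semigroup \cite{Vi}. Projective varieties of coideal subalgebras of a fixed Hopf algebra were used by Skryabin \cite{Sk}; lacking an ambient algebra, we use King's form of geometric invariant theory \cite{Ki} instead.

We do not determine when $\cS$ is semisimple, and for unipotent symmetries we obtain only the weaker Corollary~\ref{cor:aniso}. Question~\ref{q:open} lists these further directions.

\section{Definitions and basic concepts}\label{sect:basics}

We write $\FP$ for Frobenius-Perron dimension and $F^r$ for the right adjoint of a functor $F$. Two quasitriangular Hopf algebras are twist equivalent exactly when their module categories are braided equivalent. Section~\ref{subsect:algebras} concerns commutative algebras, Section~\ref{subsect:yd} Yetter-Drinfel'd modules, and Section~\ref{subsect:gradings} gradings.

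\subsection{Simple commutative algebras}\label{subsect:algebras}

Call an algebra in a finite tensor category \emph{reduced} if it has no nonzero nilpotent ideal. By the main theorem of \cite{CSZ}, an algebra is reduced if and only if it is exact, if and only if it is a finite product of simple algebras.

Let $A$ be a commutative algebra in a braided finite tensor category $\cB$. A nilpotent subobject of $A$ generates a nilpotent ideal. Moreover, $A$ is simple if and only if it is reduced and $\Hom(\one,A)=\kk$. So subalgebras of simple commutative algebras are simple. We write $\cB_A$ for the category of $A$-modules, and $\cB_A^{\loc}$ for the \emph{local} ones, whose action is unchanged by the double braiding. Local modules are closed under subquotients, and they have half-braidings with all modules.

\begin{theorem}[\cite{SY1}; for (b) see also \cite{BN}]\label{thm:sy}
Let $\cB$ be non-degenerate.
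\begin{enum}
\item If $A\in\cB$ is a simple commutative algebra, then $\cB_A$ is a finite tensor category, $\cB_A^{\loc}$ is a non-degenerate braided finite tensor category, and $\cZ(\cB_A)\simeq\cB\boxtimes(\cB_A^{\loc})^{\mathrm{rev}}$. A module $M$ has dimension $\FP M/\FP A$ in $\cB_A$, and
\[
\FP\cB_A=\frac{\FP\cB}{\FP A},\qquad \FP\cB_A^{\loc}=\frac{\FP\cB}{(\FP A)^2}.
\]
\item If $\Phi:\cB\to\cD$ is a surjective central tensor functor, then $A=\Phi^r(\one)$ is a simple commutative algebra and $\Phi$ is identified with $-\otimes A:\cB\to\cB_A$.
\end{enum}
\end{theorem}

A simple commutative algebra $L$ is \emph{Lagrangian} if $(\FP L)^2=\FP\cB$. In that case $\cB\simeq\cZ(\cB_L)$. The \emph{full center} of an algebra $E\in\cC$ is the terminal object among those $X\in\cZ(\cC)$ equipped with a morphism $X\to E$ that commutes with $E$ under the half-braiding \cite{Da}.

\begin{theorem}[\cite{SY2}; see also \cite{OU}]\label{thm:lagr}
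The full center gives a bijection from Morita classes of simple algebras in a finite tensor category $\cC$ to isomorphism classes of Lagrangian algebras in $\cZ(\cC)$. Two finite tensor categories are Morita equivalent if and only if their centers are braided equivalent.
\end{theorem}

The semisimple case of the next lemma is in \cite{DNO}.

\begin{lemma}\label{lem:goursat}
Let $\cB_1,\cB_2$ be non-degenerate and let $L\in\cB_1\boxtimes\cB_2$ be Lagrangian. Let $A_i$ be the largest subobject of $L$ lying in $\cB_i$, and put $\cS_i=(\cB_i)_{A_i}^{\loc}$. Then $L$ is an algebra in $\cS_1\boxtimes\cS_2$, and both free module functors
\[
\Phi_i:\cS_i\longrightarrow\cE:=(\cS_1\boxtimes\cS_2)_L
\]
are tensor equivalences.
\end{lemma}

\begin{proof}
Each $A_i$ is a subalgebra, hence is simple. Being commutative, $L$ is a local $A_1\boxtimes A_2$-module, so it is a simple commutative algebra in $\cS_1\boxtimes\cS_2$. Theorem~\ref{thm:sy} gives $(\FP\cE)^2=\FP\cS_1\cdot\FP\cS_2$. For $M\in\cS_1$ we have
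\[
\Hom_\cE(\Phi_1M,L)=\Hom_{A_1}(M\boxtimes\one,L)=\Hom_{A_1}(M,A_1).
\]
By rigidity $\Phi_1$ is fully faithful, and likewise so is $\Phi_2$. Thus $\FP\cS_i\le\FP\cE$, with equality only if $\Phi_i$ is an equivalence \cite[\S6.3]{EGNO}. The dimension formula forces equality for both $i$.
\end{proof}

\subsection{Yetter-Drinfel'd modules and bosonizations}\label{subsect:yd}

Let $R$ be a Hopf algebra in a non-degenerate braided finite tensor category $\cS$. Then $\YD{R}(\cS)$ is non-degenerate of dimension $(\FP R)^2\FP\cS$ \cite[Theorem~6.2]{Sh}. The forgetful functor from $\YD{R}(\cS)$ to the comodule category ${}^R\cS$ is central and surjective, with left adjoint $R\otimes-$. If $\cS=\YD{K}$ for a Hopf algebra $K$, then $\YD{R}(\cS)\simeq\YD{R\#K}\simeq\Rep D(R\#K)$ \cite{Be}.

The following combines the reconstruction theorem of \cite{LM} with the description of $\YD{R}(\cS)$ as the centralizer of $\cS^{\mathrm{rev}}$ in $\cZ({}^R\cS)$ \cite{LW} and with Theorem~\ref{thm:sy}(a); see \cite{CLR}.

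\begin{theorem}\label{thm:recon}
Let $A$ be a simple commutative algebra in a non-degenerate $\cB$, and put $\cS=\cB_A^{\loc}$. Suppose that $F:\cB_A\to\cS$ is a tensor functor which is the identity on $\cS$ and carries the half-braidings of local modules to the braiding of $\cS$. Then $R=FF^r(\one)$ is canonically a Hopf algebra in $\cS$, the functor $F$ lifts to an equivalence $\cB_A\simeq{}^R\cS$, and $X\mapsto F(X\otimes A)$ lifts to a braided equivalence $\cB\simeq\YD{R}(\cS)$.
\end{theorem}

\subsection{Gradings}\label{subsect:gradings}

A finite tensor category $\cC$ can be presented as the category of finite-dimensional modules over a finite-dimensional algebra $\Lambda$, with
\[
X\otimes Y=\Theta\otimes_{\Lambda\otimes_\kk\Lambda}(X\otimes_\kk Y)
\]
for a bimodule $\Theta$. The constraints, including the braiding if there is one, become bimodule isomorphisms.

\begin{definition}
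A \emph{grading} of $\cC$ by $\Z^r$ is a presentation in which $\Lambda$, $\Theta$ and $\one$ are $\Z^r$-graded and the constraints have degree $0$. The graded modules form a tensor category $\widehat\cC$. A tensor functor is \emph{graded} if it is given by a graded bimodule and its tensor structure has degree $0$. Equivalently, it comes from a tensor functor $\widehat\cC\to\widehat\cD$ that commutes with shifts of degree.
\end{definition}

Unless otherwise stated $r=1$, and $z\in\widehat\cC$ denotes $\one$ shifted up by one. The grading is \emph{trivial} if it is equivalent to the one concentrated in degree $0$. Then $\widehat\cC$ is the category $\cC[\Z]$ of $\Z$-graded objects of $\cC$. A grading of a Hopf algebra $H$ grades $\Rep H$ and $\Rep D(H)$. A grading of $R$ grades $\YD{R}(\cS)$, with graded objects $\YD{R}(\cS[\Z])$. If $A\in\hB$, then $\cB_A$ and $\cB_A^{\loc}$ are graded, with graded objects $\hB_A$ and $\hB_A^{\loc}$.

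We use standard facts on graded modules over finite-dimensional algebras. Simple modules and their injective hulls can be graded, uniquely up to shift. The socle of a graded module is graded. A graded functor which is an equivalence is also an equivalence on graded objects.

Now let $\cB$ be braided and take $\Lambda$ basic, so that the presentation is unique up to isomorphism. Its automorphisms form a linear algebraic group
\[
\widetilde G\subseteq GL(\Lambda)\times GL(\Theta)\times GL(\one).
\]
The algebraic group $\Autbr(\cB)$ of classes of braided autoequivalences is the quotient of $\widetilde G$ by the image of $\Lambda^\times$; see \cite{DEN}. For $\cB=\cZ(\cC)$ it is the Brauer-Picard group of $\cC$ \cite{DN}. Any graded presentation can be made basic using an idempotent of degree $0$. Thus gradings come from homomorphisms $\Gm^r\to\widetilde G$, and conjugate homomorphisms give equivalent graded categories.

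\begin{lemma}\label{lem:torus}
The group $\Autbr(\cB)$ contains $\Gm$ if and only if $\cB$ has a grading no positive multiple of which is trivial.
\end{lemma}

\begin{proof}
Along a surjection of linear algebraic groups, some positive multiple of any cocharacter lifts. So it suffices to see that $\lambda:\Gm\to\widetilde G$ has trivial image in $\Autbr(\cB)$ exactly when a multiple of the grading is trivial. If the image is trivial, then a multiple of $\lambda$ lifts to $\Lambda^\times$. The lift grades every module, naturally and compatibly with tensor products, and this identifies the graded objects with $\cB[\Z]$. The converse is clear.
\end{proof}

\section{Graded non-degenerate categories}\label{sect:graded}

Fix a graded non-degenerate braided finite tensor category $\cB$. We construct the algebra $A$ in Section~\ref{subsect:height}, show in Section~\ref{subsect:degenerate} that the grading becomes trivial on local $A$-modules, and build the functor required by Theorem~\ref{thm:recon} in Section~\ref{subsect:modules}.

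\subsection{Heights and the algebra $A$}\label{subsect:height}

\begin{lemma}\label{lem:height}
There is a unique real-valued function $h$ on the nonzero objects of $\hB$ such that, with $h(0)=-\infty$,
\[
h(z)=1,\qquad h(X\otimes Y)=h(X)+h(Y),\qquad h(X)=\max\{h(X'),h(X/X')\}
\]
for all $X,Y$ and $X'\subseteq X$. Its values are rational with bounded denominators. The uniqueness holds in any graded finite tensor category.
\end{lemma}

\begin{proof}
Let $\tp X$ be the largest degree occurring in the graded $\Lambda$-module $X$. There are finitely many simple objects up to shift, and their tensor products are nonzero. Since $\otimes$ is exact, there is a constant $c$ with
\[
|\tp(X\otimes Y)-\tp X-\tp Y|\le c
\]
for all nonzero $X,Y$. So $h(X)=\lim_n\tp(X^{\otimes n})/n$ exists and $|h-\tp|\le c$. Clearly $h(z)=1$, and the braiding shows that $h$ is additive on tensor products. The object $X^{\otimes n}$ is filtered by the objects $X'^{\otimes i}\otimes(X/X')^{\otimes(n-i)}$ for $0\le i\le n$, which gives the third property.

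Any function with the three properties differs from $\tp$ by a bounded amount, so it equals this limit. Finally, let $X_1,\dots,X_s$ represent the simple objects up to shift. The numbers $h_i=h(X_i)$ form the only real solution of
\[
h_i+h_j=\max\{h_l+n: z^n\otimes X_l\text{ is a composition factor of }X_i\otimes X_j\}.
\]
Fixing a term that attains each maximum exhibits this solution as a rational polyhedron with one point. So it is rational.
\end{proof}

We call $h(X)$ the \emph{height} of $X$. After multiplying all degrees by a positive integer, \emph{we assume from now on that $h$ takes integer values}. Each simple object of $\cB$ then has exactly one lift of height $0$. Call $Y\in\hB$ \emph{negative} if $h(Y)<0$. Call $Y$ \emph{unital} if it is equipped with an embedding $\one\to Y$ whose cokernel is negative. Tensor products of unital objects are unital.

\begin{proposition}\label{prop:A}
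There is a unital object $A$ such that every unital $Y$ has a unique morphism $Y\to A$ restricting to the identity on $\one$. It has a unique algebra structure with unit $\one\to A$. This algebra is commutative and is simple in $\cB$.
\end{proposition}

\begin{proof}
Let $I(\one)$ be the injective hull of $\one$, and let $A$ be the preimage of the largest negative subobject of $I(\one)/\one$. If $Y$ is unital, then $\one\to I(\one)$ extends to $Y$, and the extension lands in $A$. The difference of two extensions has negative image. It vanishes because $A$ has socle $\one$.

Taking $Y=A\otimes A$ defines the multiplication. Associativity, commutativity and the unit laws follow from uniqueness. Every nonzero ideal, graded or not, contains the socle $\one$.
\end{proof}

\subsection{A degeneration of the canonical algebra}\label{subsect:degenerate}

Take $\Lambda$ basic and let $C$ be the coalgebra of matrix coefficients of the forgetful functor from $\hB$ to vector spaces. Then $\hB$ is the category of finite-dimensional left $C$-comodules. The coalgebra $C$ is pointed, with a grouplike $g_X$ for each simple $X\in\hB$. Write $\cf(X)\subseteq C$ for the coefficient space of an object $X$.

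Let $\cB^{\op}$ be $\cB$ with arrows reversed, the same tensor product, and the braiding given by $c_{X,Y}^{-1}$. It is non-degenerate. The bigraded objects of $\cB\boxtimes\cB^{\op}$ are the finite-dimensional $C$-bicomodules, and
\[
C=\int^{X\in\hB}X\boxtimes X^{\op}.
\]
The maps $(X\boxtimes X^{\op})\otimes(Y\boxtimes Y^{\op})=(X\otimes Y)\boxtimes(X\otimes Y)^{\op}\to C$ make this ind-object an algebra, the \emph{canonical algebra}. It is commutative by dinaturality applied to $c_{X,Y}$, and $\cf(X)\cf(Y)=\cf(X\otimes Y)$.

Let $C_{\le n}$ be the sum of the $\cf(X)$ with $h(X)\le n$. It is also the sum of all left subcomodules of $C$ of height at most $n$. Since $C_{\le m}C_{\le n}\subseteq C_{\le m+n}$, we obtain a commutative algebra
\[
L=C_{\le0}/C_{\le-1}.
\]
Negative objects are closed under extensions, so $L$ has no nonzero negative left subcomodule. Write $\bar a$ for the image in $L$ of $a\in C_{\le0}$. For simple $X$ put
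\[
L_X=\{\bar a\in L:\Delta(a)-a\otimes g_X\in C_{\le-1}\otimes C\}.
\]
This is the largest subspace on which the right coaction is given by $g_X$, and it is a left subcomodule.

\begin{lemma}\label{lem:L}
\begin{enum}
\item If $h(X)\neq0$ then $L_X=0$. If $h(X)=0$ then $L_X$ contains $\kk\bar g_X\cong X$ with negative quotient.
\item The socle of the bicomodule $L$ is $\bigoplus_{h(X)=0}\kk\bar g_X$.
\item After forgetting the gradings, $L$ is a Lagrangian algebra in $\cB\boxtimes\cB^{\op}$.
\item The largest subobject of $L$ lying in $\cB\boxtimes\one$ is the algebra $A$.
\end{enum}
\end{lemma}

\begin{proof}
(a) Suppose $L_X\ne0$. Then $g_X\in C_{\le0}$, as $C_{\le0}$ is a subcoalgebra. The left coaction sends $\bar a\in L_X$ into $a\otimes\bar g_X+C_{\le-1}\otimes L$. Hence $L_X/\kk\bar g_X$ is negative. Since $L_X$ is not negative, $\bar g_X\neq0$, that is, $h(X)=0$. Conversely, if $h(X)=0$ then $0\ne\bar g_X\in L_X$.

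(b) A simple sub-bicomodule lies in some $L_X$ and is not negative. By (a) it is $\kk\bar g_X$.

(c) Let $Y\in\hB$ be simple with injective hull $I(Y)$. The multiplicity of $Y^{\op}$ in the second factor is computed by the exact functor $\Hom(I(Y)^{\op},-)$. This functor sends $C$ to
\[
\int^XX\otimes_\kk\Hom(X,I(Y))=I(Y),
\]
and $C_{\le n}$ to the largest subobject $I(Y)_{\le n}$ of height at most $n$. So it sends $L$ to $I(Y)_{\le0}/I(Y)_{\le-1}$. As $Y$ runs over the shifts of one simple object, these quotients run over all layers of its injective hull. Therefore $L$ has finite length, and
\[
\FP L=\sum_{Y}\FP I(Y)\,\FP Y=\FP\cB,
\]
where the sum is over the simple objects of $\cB$.

By (b), the ungraded socle of $L$ is $\bigoplus_XX\boxtimes X^{\op}$, with one summand for each simple object of $\cB$. So $\Hom(\one,L)=\kk$, and every nonzero ideal contains some $\kk\bar g_X$. The $n$th power of $\kk\bar g_X$ is the image of $\cf(X^{\otimes n})$, which is nonzero because $h(X^{\otimes n})=0$. Thus $L$ is reduced, and so it is simple and Lagrangian.

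(d) The subobject in question is $\bigoplus_nL_{z^n}=L_\one$. By (a) it is unital. The kernel of $L_\one\to A$ meets $\one$ trivially, so it is negative, hence zero. In the other direction, consider the canonical map $A\boxtimes A^{\op}\to C_{\le0}$. By dinaturality it sends $A\boxtimes(A/\one)^{\op}$ into $\cf(A/\one)\subseteq C_{\le-1}$. So it induces a map $A\boxtimes\one\to L$ extending the unit. This map is injective on the socle, hence injective. Thus $L_\one\cong A$, and the multiplications agree by Proposition~\ref{prop:A}.
\end{proof}

\begin{proposition}\label{prop:trivial}
The grading of $\cS:=\cB_A^{\loc}$ is trivial, so that $\hB_A^{\loc}=\cS[\Z]$. The height of a local module is its top degree in $\cS[\Z]$.
\end{proposition}

\begin{proof}
Forget the second grading of $L$; that is, grade $\cB\boxtimes\cB^{\op}$ by the given grading on $\cB$ and the trivial one on $\cB^{\op}$. Apply Lemma~\ref{lem:goursat}. By Lemma~\ref{lem:L}(d), $A_1=A$. The algebra $A_2$ has the form $\bigoplus_nz^n\boxtimes A_{2,n}$, and Lemma~\ref{lem:L}(b) shows that $A_{2,n}=0$ for $n\neq0$. So $A_2$ is concentrated in degree $0$, and the grading of $\cS_2$ is trivial. The equivalences $\cS\to\cE\leftarrow\cS_2$ are graded because $L$ is graded. This proves the first claim.

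For graded $A$-modules $M,N$, the kernel of $M\otimes N\to M\otimes_AN$ is a quotient of $M\otimes(A/\one)\otimes N$. Hence
\begin{equation}\label{eq:hA}
h(M\otimes_AN)=h(M)+h(N).
\end{equation}
So $h$ has the three properties of Lemma~\ref{lem:height} on $\hB_A$, and in particular on $\cS[\Z]$. The top degree has them as well, and uniqueness gives the second claim.
\end{proof}

\subsection{The modules over $A$}\label{subsect:modules}

Call $M\in\hB_A$ \emph{pure of height $n$} if all its composition factors as an $A$-module have height $n$.

\begin{lemma}\label{lem:pure}
\begin{enum}
\item Pure modules are local. Thus the pure modules of height $n$ form the degree $n$ part of $\cS[\Z]$.
\item If $M,N$ are pure and $h(M)<h(N)$, then $\Ext^1_{\hB_A}(M,N)=0$.
\end{enum}
\end{lemma}

\begin{proof}
(a) If $X$ is a nonzero subobject of a simple module $M'$, then $X\otimes A\to M'$ is onto, so $h(X)=h(M')$. Hence a pure module $M$ of height $n$ has no nonzero subobject of smaller height. Consider the difference between the action $M\otimes A\to M$ and its composite with the double braiding. It vanishes on $M\otimes\one$, so its image is a quotient of $M\otimes(A/\one)$ and has height less than $n$. It is therefore zero. The second statement follows from Proposition~\ref{prop:trivial}.

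(b) By (a), the dual of $N$ in $\hB_A$ is pure of height $-h(N)$. Tensoring with it, we may assume that $N=A$ and that $M$ is negative. In an extension $0\to A\to E\to M\to0$ the object $E$ is then unital, so Proposition~\ref{prop:A} gives $f:E\to A$. By the uniqueness there, applied to $E\otimes A$ and to $A$, the map $f$ is $A$-linear and is the identity on $A$. So the extension splits.
\end{proof}

\begin{proposition}\label{prop:gr}
There is a graded tensor functor $\gr:\cB_A\to\cS$ satisfying the hypotheses of Theorem~\ref{thm:recon}.
\end{proposition}

\begin{proof}
For $M\in\hB_A$ let $W_nM$ be the largest submodule of height at most $n$. By Lemma~\ref{lem:pure}(b), a composition series of $M$ can be rearranged so that the heights increase from bottom to top. So $W_nM$ accounts for all composition factors of height at most $n$. It follows that $W_n$ is exact and that $\gr_nM=W_nM/W_{n-1}M$ is pure of height $n$. Thus $\gr=\bigoplus_n\gr_n$ is an exact faithful functor $\hB_A\to\cS[\Z]$. It commutes with shifts and is the identity on $\cS[\Z]$.

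The filtration $\sum_{i+j=n}W_iM\otimes_AW_jN$ of $M\otimes_AN$ has layers $\bigoplus_{i+j=n}\gr_iM\otimes_A\gr_jN$. These are pure of height $n$, so the filtration is $W$. This makes $\gr$ a tensor functor. The half-braiding of a local module with $M$ is natural in $M$, so on the layers of $M$ it induces the braiding of $\cS$.
\end{proof}

\subsection{The triangular decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:recon} to $\gr$. All the data are graded, so $R=\gr\gr^r(\one)$ is a graded Hopf algebra in $\cS$ and $\cB\simeq\YD{R}(\cS)$ is a graded equivalence. For $M\in\hB_A$ we have
\[
\Hom(M,\gr^r(\one))=\Hom_\cS(\gr_0M,\one).
\]
Taking $M=W_{-1}\gr^r(\one)$ shows that $R_n=0$ for $n<0$. Letting $M$ run over $\cS$ then shows that $R_0=\one$.

For uniqueness, suppose that $\hB=\YD{R'}(\cS'[\Z])$ with $R'$ connected. By Lemma~\ref{lem:height}, $h$ is the top degree in $\cS'[\Z]$. Let $\Phi$ be the forgetful functor to graded $R'$-comodules and put $A'=\Phi^r(\one)$. The left adjoint of $\Phi$ sends $\one$ to $R'$, so $A'$ is dual to $R'$ and is therefore unital. If $Y$ is unital, then $\Hom(Y,A')=\Hom(\Phi Y,\one)$ is spanned by the projection onto $Y_0=\one$. Hence $A'\cong A$ by Proposition~\ref{prop:A}, and $\hB_A$ is the category of graded $R'$-comodules by Theorem~\ref{thm:sy}(b).

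By \eqref{eq:hA} and Lemma~\ref{lem:height}, the height of a comodule is its top degree. Since $R'$ is connected, the components of degree at most $n$ form a subcomodule, which must be $W_n$. So the pure modules of height $0$ are the objects of $\cS'$, and $\gr$ is the forgetful functor.

The resulting tensor equivalence $\cS\simeq\cS'$ sends a pure module $M$ of height $0$ to the top component of $M$ viewed in $\hB$, because $M\otimes A\to M$ has negative kernel. The positive part of $R'$ acts by zero on top components, so on them the Yetter-Drinfel'd braiding is that of $\cS'$. Thus the equivalence is braided. Finally $R\cong R'$, as both are reconstructed from $\gr$.
\end{proof}

\begin{remark}\label{rem:second}
Suppose that the grading is the first component of a $\Z^2$-grading. Then $I(\one)$ is bigraded. The subobject $A$, its multiplication and the filtration $W$ are canonical, so they are invariant under the second copy of $\Gm$. Hence $\cS$ inherits the second grading, $R$ is a Hopf algebra in the corresponding category $\widehat\cS$, and the equivalence $\cB\simeq\YD{R}(\cS)$ respects both gradings.
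\end{remark}

\begin{example}
Grade $T_n(q)$ by $\deg x=1$ and let $\cB=\Rep D(T_n(q))$. Then $\cS=\YD{\Z/n\Z}$ and $R=\kk[x]/(x^n)$. The algebra $A$ is dual to $R$, and it is $\kk[u]/(u^n)$ with $\deg u=-1$, $g\cdot u=qu$ and $x\cdot u=1$.
\end{example}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) For $\cB=\Rep Q$ the height is the top degree, so no rescaling is needed. On pure modules of height $0$ the functor $M\mapsto M_0$ is exact and faithful. It is monoidal because $M\otimes N\to M\otimes_AN$ has negative kernel. So $\cS=\Rep J$ for a factorizable Hopf algebra $J$, and $\YD{R}(\Rep J)$ is the module category of the double bosonization \cite{Ma,LW}.

If $R=\kk$, then every graded $Q$-module is a direct sum of pure ones. A pure module of height $n$ has a dual of height $-n$, so it is concentrated in degree $n$. This forces $Q=Q_0$.

(b) Let $\cC_0$ be a finite tensor category and $R$ a Hopf algebra in $\cZ(\cC_0)$. The forgetful functor $\YD{R}(\cZ(\cC_0))\to{}^R\cC_0$ is central and surjective. Its target has dimension $\FP R\cdot\FP\cC_0$, the square root of that of its source. Theorem~\ref{thm:sy} then gives
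\begin{equation}\label{eq:center}
\YD{R}(\cZ(\cC_0))\simeq\cZ({}^R\cC_0).
\end{equation}
If $R\neq\one$ is connected graded, then no multiple of the induced grading is trivial, by the uniqueness in Theorem~\ref{thm:main}. Lemma~\ref{lem:torus} gives one implication.

Conversely, suppose that $\Autbr(\cZ(\cC))$ contains $\Gm$. By Lemma~\ref{lem:torus} and Theorem~\ref{thm:main}, $\cZ(\cC)\simeq\YD{R}(\cS)$ with $R\neq\one$ and $\cS=\cZ(\cC)_A^{\loc}$. We show that $\cS$ is a center (compare \cite[\S5]{OU}). View $A$ as an algebra in $\cC$ and choose a simple quotient $E$. As $A$ is commutative, the map $A\to E$ induces an algebra map from $A$ to the full center of $E$. This full center is Lagrangian in $\cZ(\cC)$ by Theorem~\ref{thm:lagr}, and hence in $\cS$ by Theorem~\ref{thm:sy}(a). So $\cS\simeq\cZ(\cC_0)$ for some $\cC_0$. Now \eqref{eq:center} and Theorem~\ref{thm:lagr} finish the proof.
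\end{proof}

\section{Bosonizations of Nichols algebras}\label{sect:nichols}

\subsection{Reflections}

Let $K$ be a semisimple Hopf algebra, so that $\cS=\YD{K}$ is semisimple. Let $V=V_1\oplus\dots\oplus V_\theta$ be a sum of simple objects of $\cS$ with $\dim\nic(V)<\infty$. The $i$th \emph{reflection} $\rho_iV$ is obtained by replacing $V_i$ with $V_i^*$, and each other $V_j$ with the last nonzero $(\operatorname{ad}V_i)^{m_{ij}}V_j$. These summands are again simple. Give each $V_j$ any degree $n_j\in\Z$, and give the new summands the degrees $-n_i$ and $n_j+m_{ij}n_i$.

\begin{theorem}[\cite{AHS,HS,BLS}]\label{thm:refl}
There is a graded object $N$ of $\cS$ with graded isomorphisms $\nic(V)\cong N\otimes\nic(V_i)$ and $\nic(\rho_iV)\cong N\otimes\nic(V_i^*)$. Moreover, there is a braided equivalence $\YD{\nic(V)}(\cS)\simeq\YD{\nic(\rho_iV)}(\cS)$.
\end{theorem}

This equivalence leaves the underlying objects of $\cS$ unchanged. The new actions, coactions and tensor structure are composed of the old structure maps and the pairing of $\nic(V_i)$ with $\nic(V_i^*)$, all of degree $0$. So the equivalence is graded.

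\subsection{The isomorphism theorem}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Theorem~\ref{thm:refl} gives (b)$\Rightarrow$(a). Assume (a), put $\cS'=\YD{K'}$, and identify
\[
\cB=\YD{\nic(V)}(\cS)\simeq\YD{\nic(V')}(\cS').
\]
The usual gradings of the two Nichols algebras give cocharacters $\lambda$ and $\mu$ of $\widetilde G$. Maximal tori of $\widetilde G$ are conjugate, so after conjugating $\mu$ we may assume that $\lambda$ and $\mu$ commute.

By uniqueness, the pair attached to $\lambda$ by Theorem~\ref{thm:main} is $(\cS,\nic(V))$. By Remark~\ref{rem:second}, $\mu$ induces a grading of $\cS$. The algebra attached to a multiple of this grading by Proposition~\ref{prop:A} has socle $\one$, so it equals $\one$ because $\cS$ is semisimple. After replacing $\mu$ by that multiple, Proposition~\ref{prop:trivial} shows that the grading of $\cS$ is trivial. Remark~\ref{rem:second} now says that $\mu$ comes from a second grading of the Hopf algebra $\nic(V)$ in $\cS$, compatible with the first. So we may take the simple summands $V_j$ to be homogeneous for $\mu$, of degrees $n_j\in\Z$.

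Let $m\le0$ be the lowest $\mu$-degree in $\nic(V)$. If $n_i<0$, then the lowest degree of $\nic(V_i)$ is negative, while that of $\nic(V_i^*)$ is $0$. By Theorem~\ref{thm:refl}, passing to $\rho_iV$ strictly increases $m$ and does not change the $\mu$-graded category $\cB$. After finitely many steps we reach an iterated reflection $U$ of $V$ whose summands all have non-negative degree.

The Hopf algebra $H=\nic(U)\#K$ is then non-negatively graded by $\mu$. Its degree $0$ part is $H_0=\nic(U_0)\#K$, where $U_0$ is the degree $0$ part of $U$. By Radford's projection theorem, $H=R\#H_0$ with $R$ connected graded. So the $\mu$-graded category $\cB$ is $\YD{R}(\YD{H_0})$. The uniqueness in Theorem~\ref{thm:main} gives a braided equivalence $\YD{H_0}\to\cS'$ taking $R$ to $\nic(V')$.

Since $\cS'$ is semisimple, so are $D(H_0)$ and $H_0$. Hence $U_0=0$, $H_0=K$ and $R=\nic(U)$. Taking primitive elements gives (b).
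\end{proof}

\subsection{Pointed Hopf algebras over abelian groups}

Let $H$ be pointed with abelian group of grouplikes $\Gamma$. Its infinitesimal braiding $V$ is a sum of one-dimensional Yetter-Drinfel'd modules, which we record as a multiset
\[
\Pi(H)=\{\beta_1,\dots,\beta_\theta\}\subseteq\Gamma\times\widehat\Gamma.
\]
Give $\Gamma\times\widehat\Gamma$ the quadratic form $(g,\chi)\mapsto\chi(g)$. The reflection $\rho_i$ replaces $\beta_i$ by $\beta_i^{-1}$, and $\beta_j$ by $\beta_j\beta_i^{m_{ij}}$ for $j\ne i$.

\begin{corollary}\label{cor:pointed}
For pointed Hopf algebras $H,H'$ with abelian groups of grouplikes $\Gamma,\Gamma'$, the following are equivalent.
\begin{enum}
\item The quasitriangular Hopf algebras $D(H)$ and $D(H')$ are twist equivalent.
\item The tensor categories $\Rep H$ and $\Rep H'$ are Morita equivalent.
\item Some isometry $\Gamma\times\widehat\Gamma\to\Gamma'\times\widehat{\Gamma'}$ takes an iterated reflection of $\Pi(H)$ to $\Pi(H')$.
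\end{enum}
\end{corollary}

\begin{proof}
Parts (a) and (b) are equivalent by Theorem~\ref{thm:lagr}. By \cite{An,AG}, $H$ is a cocycle deformation of $\nic(V)\#\kk\Gamma$, so the two have braided equivalent categories of Yetter-Drinfel'd modules. The same holds for $H'$. Braided equivalences $\YD{\Gamma}\to\YD{\Gamma'}$ correspond to isometries \cite[\S8.4]{EGNO}. Now apply Theorem~\ref{thm:iso}.
\end{proof}

\begin{example}
For the Hopf algebra $H_n(\zeta,m,t)$ of \cite{Cl}, the multiset $\Pi$ consists of the vector $(m,t)$ in $(\Z/n\Z)^2$, with the form $(a,b)\mapsto\zeta^{ab}$. The only reflection is inversion, which is an isometry. So two of these Hopf algebras have twist equivalent doubles exactly when an isometry matches their vectors.
\end{example}

\section{The variety of simple module algebras}\label{sect:moduli}

\subsection{Commutative algebras}

Fix a presentation $(\Lambda,\Theta,\one)$ of a finite tensor category. A \emph{family} of algebras over a variety is a vector bundle with a $\Lambda$-action and with bundle maps giving a multiplication and a unit on each fiber. Varieties are reduced but need not be irreducible.

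\begin{proposition}\label{prop:git}
Let $\cB$ be a braided finite tensor category and let $d\ge1$. The simple commutative algebras in $\cB$ whose underlying $\Lambda$-module has dimension $d$ have a projective coarse moduli space.
\end{proposition}

\begin{proof}
Put $L=\kk^d$. The commutative algebra structures on $L$ form a closed subvariety
\[
Z\subseteq\Hom_\kk(\Lambda\otimes_\kk L,L)\oplus\Hom_\kk(\Theta\otimes_\kk L\otimes_\kk L,L)\oplus\Hom_\kk(\one,L),
\]
and the $GL(L)$-orbits are the isomorphism classes. A cocharacter of $GL(L)$ is a decomposition $L=\bigoplus_iL_i$. It has a limit at a point of $Z$ exactly when the spaces $F^i=\bigoplus_{j\ge i}L_j$ are subobjects with $F^iF^j\subseteq F^{i+j}$ and $\one\subseteq F^0$. The limit is then the associated graded algebra.

We linearize by $\det^{-1}$ and use King's criterion \cite[Proposition~2.5]{Ki}. A point is semistable if and only if $\sum_ii\dim L_i\le0$ for every cocharacter having a limit there. It is stable if and only if, in addition, equality holds only for the trivial cocharacter.

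If $L$ is reduced, then $F^1=0$, since $F^1$ is nilpotent. So $L$ is stable. If $L$ is not reduced, then it has an ideal $N\neq0$ with $N^2=0$, and the filtration $F^0=L$, $F^1=N$, $F^2=0$ shows that $L$ is not semistable. Thus the stable and semistable loci both equal the set $Z^s$ of reduced algebras. Consequently there is a geometric quotient $Z^s/GL(L)$, and it is projective over $\operatorname{Spec}\kk[Z]^{GL(L)}$.

We claim that this base is finite. Choose a composition series $\one=L^0\subset L^1\subset\dots\subset L^r=L$. Give $L^0$ the weight $0$, and a complement of $L^{j-1}$ in $L^j$ the weight $-(r+j)$. The limit exists and is $\one\oplus N$ with $N$ semisimple and $N^2=0$. There are finitely many such algebras, so there are finitely many closed orbits. Hence $Z^s/GL(L)$ is projective.

It remains to see that the simple algebras form an open and closed subset of $Z^s$. They are defined by $\dim\Hom(\one,L)=1$, an open condition. For closedness, let $\mathcal L$ be a family over $\kk[[s]]$ whose special fiber is a product of two nonzero ideals, and let $I_1,I_2\subseteq\mathcal L$ be their preimages. Then $I_1+I_2=\mathcal L$ and $I_1I_2\subseteq s\mathcal L\subseteq I_1\cap I_2$. It follows that $I_1^n+I_2^n=\mathcal L$ and
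\[
I_1^n\cap I_2^n=(I_1^n\cap I_2^n)(I_1^n+I_2^n)\subseteq I_1^nI_2^n\subseteq s^n\mathcal L\subseteq I_1^n\cap I_2^n.
\]
So the algebras $\mathcal L/s^n\mathcal L$ split compatibly as products. Therefore $\mathcal L$ splits, and so does its generic fiber. Thus a simple algebra cannot specialize to a non-simple point of $Z^s$.
\end{proof}

\subsection{Arbitrary simple algebras}

\begin{proof}[Proof of Theorem~\ref{thm:moduli}]
Apply Proposition~\ref{prop:git} to $\cZ(\cC)$. The multiplicities of the simple objects are ranks of idempotents, so they are locally constant in families, and so is $\FP$. Objects of a given $\FP$ have bounded dimension $d$. Hence the Lagrangian algebras have a projective coarse moduli space $\cY$. By Theorem~\ref{thm:lagr}, its points are the Morita classes of simple algebras in $\cC$.

Let $(E_y)$ be a family of simple algebras in $\cC$. Let $I$ be the right adjoint of the forgetful functor $\cZ(\cC)\to\cC$, which is exact. By its universal property, the full center of $E_y$ is the kernel of a map $I(E_y)\to I(E_y\otimes E_y^*)$ given by the commutator. These maps form a map of vector bundles. The multiplicity of each simple object in the kernel is upper semicontinuous in $y$. The sum of these multiplicities, weighted by $\FP$, is the constant $\FP\cC$. So each multiplicity is locally constant, and the kernels form a subbundle. This is a family of Lagrangian algebras, and it induces the required morphism to $\cY$.
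\end{proof}

Compactness gives a partial analogue of Theorem~\ref{thm:main} for continuous symmetries that need not come from a torus.

\begin{corollary}\label{cor:aniso}
If $\cB$ is non-degenerate and $\Autbr(\cB)$ is infinite, then $\cB$ contains a simple commutative algebra other than $\one$.
\end{corollary}

\begin{proof}
Suppose that it contains none. Let $\cY$ be the moduli space of Lagrangian algebras in $\cB\boxtimes\cB^{\mathrm{rev}}\simeq\cZ(\cB)$, on which $\Autbr(\cB)$ acts algebraically through the first factor. For $L\in\cY$, Lemma~\ref{lem:goursat} gives a tensor autoequivalence $\phi_L=\Phi_2^{-1}\Phi_1$ of $\cB$. It is braided because the two factors centralize each other.

The algebra $L$ is recovered from $\phi_L$ as the value at $\one$ of the right adjoint of $X\boxtimes Y\mapsto\phi_L(X)\otimes Y$. Also $\phi_{gL}=\phi_Lg^{-1}$ for $g\in\Autbr(\cB)$. So the action is simply transitive, and the affine variety $\Autbr(\cB)$ is isomorphic to the projective variety $\cY$. It is therefore finite.
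\end{proof}

\begin{question}\label{q:open}
Let $\cB$ be a non-degenerate braided finite tensor category. If $\Autbr(\cB)$ is infinite, must it contain $\Gm$? For which Hopf algebras $H$ does repeated application of Theorem~\ref{thm:main} to $\Rep D(H)$ end in a semisimple category?
\end{question}

\end{document}
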